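\documentclass[12pt]{iopart}
\usepackage{iopams,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\RE}{\mathrm{Re}\,}
\newcommand{\IM}{\mathrm{Im}\,}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bb}{\mathbf{b}}
\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\para}{\medskip\refstepcounter{para}\noindent{\bf (\thepara)}\ }
\newtheorem{theo}{Theorem}
\newtheorem{pr}{Proposition}

\begin{document}

\title[The Inversion Relation]{The Inversion Relation:\\
Reflection Positivity and the Free Energy of Yang-Baxter Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the inversion relation method gives the true free energy of lattice models built from Hermitian, crossing-symmetric solutions of the Yang-Baxter equation with non-negative weights, under two non-degeneracy conditions. The analyticity which the method normally assumes is derived from reflection positivity. No Bethe ansatz is used. When the face operator is invertible throughout the physical strip, weights of either sign are allowed, and the largest eigenvalue is found to within a bounded factor at every even size.

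We apply this to the two-colour models of the bubble algebra, to the eight-vertex and Andrews-Baxter-Forrester models, and to the dilute $A_3$ model, the solvable companion of the Ising model in a magnetic field.
\end{abstract}

\section{Introduction}

The multi-colour algebras of Grimm and Pearce \cite{GP} grew out of the discovery of the dilute lattice models \cite{Roche,WNS}, one of which is expected to share the critical behaviour of the Ising model in a field. Grimm and Martin \cite{GM} realised the two-colour Temperley-Lieb algebra by diagrams, as the {\em bubble algebra}, and found its generic representation theory. (For roots of unity see \cite{Hm}.) Such algebras are built to deliver solutions of the Yang-Baxter equation, and hence commuting transfer matrices. But the quantity one wants from a lattice model is the largest eigenvalue of its transfer matrix at large size, and commutativity does not supply this.

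In practice the gap is bridged by the inversion relation method \cite{Str,Zam,Sha,B82}. The partition function per site $\kappa(u)$ is taken to obey
\begin{equation}\label{invrel}
\kappa(u)\kappa(-u)=\rho(u),\qquad \kappa(u)=\kappa(\chi-u),
\end{equation}
where $u$ is the spectral parameter, $\chi$ the crossing parameter, and $\rho$ is read off from a single face. These equations have many solutions. One is selected by {\em assuming}\/ that $\log\kappa$ is analytic in the physical strip $0<\RE u<\chi$. An assumption of this kind enters the solution of the eight-vertex model \cite{B72,Baxter}, of the dilute models \cite{WNS,WPSN}, and the analysis of functional equations at finite size \cite{Pea,KP}. It is usually supported by series expansions or numerical work. Proofs of the resulting formulae are known in particular cases, notably for free fermions, for the six-vertex model \cite{Lieb67,DKKMT}, and for the eight-vertex model on its supersymmetric line \cite{HL}. We know of no general proof, nor of one for the general eight-vertex model or the dilute $A_3$ model.

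In this paper we prove the assumption for a wide class of models. We first show that a leading eigenvalue has no zeros in a certain strip, at every even size (Theorem~\ref{zeros}). If the face operator is invertible throughout the physical strip, this fixes the largest eigenvalue to within a bounded factor (Theorem~\ref{main1}). If it is not, but the weights are non-negative, the free energy is still the one predicted by \eref{invrel} (Theorem~\ref{main2}). The dilute $A_3$ model falls under neither case, and we treat it by a further argument (Theorem~\ref{dilute}).

Three older ideas go into the proofs. Firstly, as in the theory of reflection positivity \cite{FILS,Lieb89}, a state of a ring is regarded as a matrix indexed by the states of its two halves. Secondly, the free energy is additive over regions with different spectral parameters, as in Baxter's $Z$-invariance \cite{B78}. Thirdly, in section~\ref{Sdil} we use a standard inversion identity (cf.\ \cite{Pea}). The new observation is that the Yang-Baxter equation turns a product of {\em two}\/ transfer matrices, at mirror-image complex values of $u$, into a completely positive map. The squared modulus of the eigenvalue is then a sum of squares.

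We begin by fixing the class of models.

\section{Face operators and transfer matrices}

\para
Fix a finite connected graph, with loops and multiple edges allowed. Its vertices are called {\em heights}. Let $E$ be the number of oriented edges and $\bar e$ the reverse of the edge $e$ (a loop may be its own reverse). Fix numbers $\mu(e)>0$ with $\mu(\bar e)=1/\mu(e)$, and extend $\mu$ multiplicatively to paths. Let $H_m$ be the Hilbert space with the paths of $m$ steps as orthonormal basis. Vertex models are the case of one height.

A {\em face operator}\/ $X(u)$ acts on $H_2$, preserves the endpoints of a path and its value of $\mu$, and has entries which are entire functions of finite order. (Polynomial, trigonometric and theta function weights all qualify.) Write $X_j(u)$ for its action on steps $j,j+1$ of a longer path. We picture $\langle lt|X(u)|br\rangle$ as the weight of a square with left, top, bottom and right edges $l,t,b,r$, oriented upwards and rightwards. Throughout we assume that $X(0)$ is a positive scalar and that, for some $\chi>0$,
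\begin{eqnarray}
X_1(u)X_2(u+v)X_1(v)=X_2(v)X_1(u+v)X_2(u), \label{ybe}\\
X(u)X(-u)=\rho(u), \label{uni}\\
X(u)^\dagger=X(\bar u), \label{herm}\\
\langle r\bar t\,|X(\chi-\bar u)|\bar b\, l\rangle
=\sqrt{\mu(t)/\mu(b)}\;\overline{\langle lt|X(u)|br\rangle}. \label{cross}
\end{eqnarray}
Here $\rho$ is a scalar function. Equation \eref{herm} describes reflection of the square in a diagonal, and \eref{cross} (crossing symmetry) describes reflection in a vertical line.

Let $s\le\chi$ be maximal such that $\rho$ has no zeros in $|\RE u|<s$. We assume $s>0$. Then $X(iy)/\sqrt{\rho(iy)}$ is unitary for real $y$, and by continuity from $t=0$
\begin{equation}\label{posdef}
X(t)\ \mbox{is positive definite for}\ -s<t<s.
\end{equation}
Call a point $u$ {\em good}\/ if $\rho(u)\ne0$ or $\rho(\chi-u)\neq0$.

\para
For each height $a$ put $\omega_a=\sum_e\sqrt{\mu(e)}\,|e\bar e\rangle$, summed over the edges leaving $a$. Setting $u=0$ in \eref{cross} gives
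\begin{equation}\label{cup}
X(\chi)=\sqrt{\rho(0)}\,\sum_a|\omega_a\rangle\langle\omega_a| .
\end{equation}
Combining \eref{herm} and \eref{cross} gives the reflection in a horizontal line,
\begin{equation}\label{horiz}
\langle \bar l\,b|X(\chi-\bar u)|t\bar r\rangle
=\sqrt{\mu(r)/\mu(l)}\;\overline{\langle lt|X(u)|br\rangle}.
\end{equation}
Let the {\em cap}\/ $\Omega_j$ contract steps $j,j+1$ of a path with the $\omega_a$. By \eref{horiz} and \eref{herm} we have $\Omega_1X_2(\chi+v)=\Omega_2X_1(-v)$, and so
\begin{equation}\label{slide}
\Omega_1X_2(v+\chi)X_1(v)=\rho(v)\,\Omega_2 .
\end{equation}

\para
A row of $n$ faces is the operator $A(u)=X_1(u)\cdots X_n(u)$ on $H_{n+1}$. Its blocks $A_{lr}(u)$ act on $H_n$ by
$\langle\bt|A_{lr}|\bb\rangle=\langle l\bt|A|\bb r\rangle$.
Two rows, the upper with parameter $u$ and the lower with parameter $v$, give
\[
D(u,v)=X_2(u)X_1(v)\,X_3(u)X_2(v)\cdots X_{n+1}(u)X_n(v).
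\]
This has blocks $D_{LR}(u,v)=A_{l_2r_2}(u)A_{l_1r_1}(v)$, indexed by two-step paths $L=l_1l_2$ and $R=r_1r_2$. Repeated use of \eref{ybe} gives
\begin{equation}\label{train}
X_1(u-v)\,D(u,v)=D(v,u)\,X_{n+1}(u-v).
\end{equation}

The transfer matrix $T_N(u)$ is $\sum_lA_{ll}(u)$, with $n=N$, acting on closed paths of length $N$. We always take $N$ even. By \eref{train} these matrices commute. By \eref{horiz}, whose prefactors cancel around a row,
\begin{equation}\label{normal}
T_N(u)^\dagger=T_N(\chi-\bar u).
\end{equation}
So they have a common orthonormal eigenbasis, and $\|T_N(u)\|$ is the largest modulus of an eigenvalue. We may also give the faces of a row different parameters $u_j+w$. The resulting matrices commute for different $w$, for the same reason.

\para\label{PL}
We need two classical facts \cite{Tit}. The first is the minimum modulus theorem. If $g\not\equiv0$ is entire of finite order, then $\log|g(u)|$ is bounded below by a polynomial in $|u|$, outside discs about the zeros whose radii have finite sum. In particular $|\log\rho(iy)|$ grows at most polynomially, and such a lower bound for $g$ holds on a sequence of horizontal segments across the physical strip, with heights tending to $\pm\infty$. The second is the maximum principle for the strip. A subharmonic function which is at most $C$ on the two edges, and is bounded above by a polynomial on such a sequence of segments, is at most $C$ throughout.

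Let $\varphi$ be the harmonic function of polynomial growth in the strip which equals $\frac12\log\rho(iy)$ at $u=iy$ and at $u=\chi+iy$. For real $u$ it is
\begin{equation}\label{phi}
\varphi(u)=\frac1{2\chi}\int_{-\infty}^{\infty}
\frac{\sin(\pi u/\chi)\cosh(\pi y/\chi)}{\cosh^2(\pi y/\chi)-\cos^2(\pi u/\chi)}\,\log\rho(iy)\,dy .
\end{equation}
This is the value of $\log|\kappa|$ predicted by the inversion relation method.

On the left edge $T_N(iy)$ is $\rho(iy)^{N/2}$ times a sum of $E$ blocks of a unitary matrix. The right edge follows by \eref{normal}. Since $\log\|T_N\|-N\varphi$ is subharmonic, we obtain
\begin{pr}\label{upper}
$\|T_N(u)\|\le E\,\ee^{N\varphi(u)}$ for $0\le\RE u\le\chi$.
\end{pr}
The difficulty lies in the opposite inequality. It would fail if every eigenvalue had of order $N$ zeros well inside the strip.

\section{Reflection positivity and zeros}

\para
Let $N=2n$. A closed path of length $N$ consists of an $n$-step path followed by the reverse of a second $n$-step path with the same endpoints. A state of the ring is therefore a matrix $\psi$ on $H_n$ which is block diagonal with respect to the pair of endpoints. Write $P_{ac}$ for the projector onto the paths from $a$ to $c$.

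Consider a row of $n$ faces with parameter $u$ followed by $n$ faces with parameter $\chi-\bar v$. The second half is the mirror image of a half row with parameter $v$. So by \eref{cross} and conservation of $\mu$ the transfer matrix is
\begin{equation}\label{Phi}
\Phi(u,v):\ \psi\ \mapsto\ \sum_{l,r}\sqrt{\mu(r)/\mu(l)}\;A_{lr}(u)\,\psi\,A_{lr}(v)^\dagger .
\end{equation}
For real $z$ put
\[
T^z(w)=\Phi(z+w,\,z-\bar w).
\]
This is the row with $n$ faces at $z+w$ and $n$ faces at $\chi-z+w$. For fixed $z$ these matrices commute and are entire in $w$. The homogeneous row is $T^{\chi/2}(w)=T_N(\chi/2+w)$.

\para
For real $y$ the map $T^z(iy)$ preserves the cone of positive semidefinite matrices. Recall the Perron-Frobenius theorem for cones: a linear map preserving a closed, convex, pointed cone with non-empty interior has its spectral radius as an eigenvalue, with an eigenvector in the cone.

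The semidefinite eigenvectors belonging to the spectral radius of $T^z(0)$ thus form a non-zero cone, which every $T^z(iy)$ preserves. Among its non-zero closed convex invariant subcones choose one, $K$, whose span has least dimension. Each $T^z(iy)$ has an eigenvector in $K$, and the intersection of $K$ with that eigenspace is again invariant. By minimality $T^z(iy)$ is a scalar on $K$. By analyticity so is every $T^z(w)$.

Fix $0\neq\psi\in K$, with eigenvalue $\Lambda^z(w)$. Since $\Phi(v,u)\psi=(\Phi(u,v)\psi)^\dagger$, we have $\Lambda^z(-\bar w)=\overline{\Lambda^z(w)}$.

\para
Now let $|\RE w|<s/2$, and put $u=z+w$ and $v=z-\bar w$. Then
\[
|\Lambda^z(w)|^2\,\psi=\Phi(u,v)\Phi(v,u)\psi
=\sum_{L,R}\sqrt{\mu(R)/\mu(L)}\;D_{LR}(u,v)\,\psi\,D_{LR}(v,u)^\dagger .
\]
The difference $u-v=2\,\RE w$ is real, so $Y=X(u-v)$ is positive definite by \eref{posdef}. Define
\begin{equation}\label{Bdef}
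B=Y_1^{1/2}\,D(u,v)\,Y_{n+1}^{-1/2}.
\end{equation}
By \eref{train} we have
\[
D(u,v)=Y_1^{-1/2}B\,Y_{n+1}^{1/2},\qquad D(v,u)=Y_1^{1/2}B\,Y_{n+1}^{-1/2}.
\]
Substitute these above. The powers of $Y$ are Hermitian and commute with $\mu$, so they cancel in the sums over $L$ and $R$. This leaves the basic identity
\begin{equation}\label{squares}
|\Lambda^z(w)|^2\,\psi=\sum_{L,R}\sqrt{\mu(R)/\mu(L)}\;B_{LR}\,\psi\,B_{LR}^\dagger .
\end{equation}
Every term is positive semidefinite. The sums may be taken over any orthonormal basis of $H_2$ adapted to the endpoints and to $\mu$.

\para
Suppose that $\Lambda^z(w)=0$. Then every $B_{LR}$ annihilates the range of $\psi$, and hence so does every product $A_{l_2r_2}(u)A_{l_1r_1}(v)$.

But at a good point $u$ the blocks $A_{lr}(u)$ have no common kernel. If $\rho(u)\ne0$ this is because $A(u)$ is invertible. If $\rho(\chi-u)\ne0$ it is because $A(\chi-\bar u)$ is invertible, and by \eref{cross} its blocks are positive multiples of the complex conjugates of the $A_{lr}(u)$, with paths reversed. So if $u$ and $v$ are both good then $\psi=0$, a contradiction. This proves
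\begin{theo}\label{zeros}
For each real $z$ and even $N$, the matrices $T^z(w)$ have a common eigenvector $\psi\ge0$ whose eigenvalue $\Lambda^z(w)$ is the spectral radius at $w=0$. This eigenvalue is non-zero whenever $|\RE w|<s/2$ and the points $z+w$ and $z-\bar w$ are good.
\end{theo}

\section{The free energy}

\subsection{The case $s=\chi$}

Take $z=\chi/2$ and write $\Lambda_N(u)=\Lambda^z(u-\chi/2)$. When $s=\chi$, Theorem~\ref{zeros} says that $\Lambda_N$ has no zeros in the open physical strip. We now bound it from below on the edges.

Let $u\to\chi+iy$ from inside the strip in \eref{squares}, so that $v=\chi-\bar u\to iy$ and $Y\to X(\chi)$. By \eref{cup}, for each height $a$ the matrix $Y$ has a unit eigenvector tending to $\omega_a/\|\omega_a\|$, with eigenvalue tending to $\sqrt{\rho(0)}\,\|\omega_a\|^2$. Use an eigenbasis of $Y$ in \eref{squares}, and keep only the terms in which $L$ and $R$ are these vectors, for heights $a$ and $c$ say. They have $\mu(L)=\mu(R)=1$.

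Applying \eref{slide} to each column gives
\begin{equation}\label{slide2}
\Omega_1D(v+\chi,v)=\rho(v)^n\,\Omega_{n+1}.
\end{equation}
Hence
\[
B_{LR}\ \to\ \frac{\|\omega_a\|}{\|\omega_c\|}\cdot
\frac{\rho(iy)^n\|\omega_c\|^2}{\|\omega_a\|\,\|\omega_c\|}\,P_{ac}
=\rho(iy)^nP_{ac}.
\]
Since $\sum_{a,c}P_{ac}\psi P_{ac}=\psi$, it follows that $|\Lambda_N(\chi+iy)|^2\ge\rho(iy)^N$. The left edge follows by \eref{normal}.

Thus $N\varphi-\log|\Lambda_N|$ is harmonic in the strip and non-positive on its edges. The function $\Lambda_N$ is entire of finite order, so (\ref{PL}) applies. Together with Proposition~\ref{upper} this gives
\begin{theo}\label{main1}
Suppose that $\rho$ has no zeros in $|\RE u|<\chi$. Then for every even $N$ the transfer matrix has an eigenvalue $\Lambda_N(u)$ such that, throughout $0\le\RE u\le\chi$,
\[
\ee^{N\varphi(u)}\le|\Lambda_N(u)|\le\|T_N(u)\|\le E\,\ee^{N\varphi(u)} .
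\]
\end{theo}
Note that nothing has been assumed here about the signs of the weights.

\subsection{Non-negative weights}

When $s<\chi$, Theorem~\ref{zeros} for the homogeneous row covers only the middle of the strip. We reach the rest by varying $z$. Assume that
\begin{itemize}
\item[(P1)] each weight is either identically zero or strictly positive on $0<u<\chi$;
\item[(P2)] the non-negative matrix $T_N(\chi/2)$ is irreducible for all large even $N$;
\item[(P3)] every point of the open physical strip is good.
\end{itemize}
The last condition rules out, for example, a scalar factor in $X(u)$ with zeros in the strip.

\para
By (P1), all rows of length $N$ with parameters in $(0,\chi)$ have the same pattern of non-zero entries. This pattern is irreducible by (P2) and symmetric by \eref{normal}. So for large $N$ the $T_N(u)$ share a positive Perron vector. Write $\Lambda_N(u)$ for its eigenvalue, so that $\Lambda_N(u)=\Lambda_N(\chi-u)=\|T_N(u)\|$ for $0<u<\chi$.

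Likewise, for $0<z<\chi$ the Perron root of $T^z(0)$ is simple, so the vector $\psi$ of Theorem~\ref{zeros} is its Perron vector. Hence $\Lambda^z_N(w)$ (we now display $N$) is the Perron root of $T^z(w)$ whenever $z\pm w\in(0,\chi)$.

\begin{pr}\label{add}
The limit $F(u)=\lim_NN^{-1}\log\Lambda_N(u)$ exists for $0<u<\chi$. For $z\pm w\in(0,\chi)$,
\begin{equation}\label{additive}
\lim_N N^{-1}\log\Lambda^z_N(w)=\frac{F(z+w)+F(z-w)}{2}.
\end{equation}
\end{pr}
\noindent{\em Proof:}
Reflect a torus of $M$ rows and $N=2n$ columns in the diagonal, with $M$ even. By \eref{herm},
\[
\Tr\,T^z(w)^M=\Tr\,Q_M^{\,n},\qquad Q_M=T_M(z+w)\,T_M(\chi-z+w).
\]
The spectral radius of $Q_M$ is $q_M=\Lambda_M(z+w)\Lambda_M(z-w)$. Both $Q_M$ and $T^z(w)^2$ are non-negative with positive diagonal. So the traces of their powers grow at exactly the rates given by their spectral radii.

The right side is at most $E^Mq_M^n$. Letting $M\to\infty$ gives
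\[
n^{-1}\log\Lambda_N^z(w)\le\liminf_M M^{-1}\log q_M+n^{-1}\log E .
\]
The left side is at most $E^N\Lambda^z_N(w)^M$. Letting $n\to\infty$ gives
\[
M^{-1}\log q_M\le\liminf_n n^{-1}\log\Lambda^z_N(w)+2M^{-1}\log E .
\]
So the two sequences converge to a common limit, which is finite by (P1). The case $w=0$ defines $F$, and \eref{additive} follows. \hfill$\square$

\para
Put $\sigma(z)=\min(s/2,z,\chi-z)$. By Theorem~\ref{zeros} and (P3), the functions $N^{-1}\log\Lambda^z_N(w)$ are holomorphic in $|\RE w|<\sigma(z)$. Their real parts are locally bounded above, uniformly in $N$, and they converge for real $w$. By Vitali's theorem they converge in this whole strip to a holomorphic function $g_z(w)$, which extends the right side of \eref{additive}.

The case $z=\chi/2$ shows that $F$ extends holomorphically to $|\RE u-\chi/2|<s/2$. Suppose that it extends to $a<\RE u<\chi-a$, where $0<a<\chi/2$. Take $z$ slightly larger than $a$. Then the formula
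\[
F(z-w)=2g_z(w)-F(z+w),\qquad 0\le\RE w<\min(\sigma(z),\chi-a-z),
\]
continues $F$ to a strip reaching beyond the line $\RE u=a$. The symmetry $F(u)=F(\chi-u)$ does the same on the other side. Hence $F$ is holomorphic in the whole open physical strip. As $F$ is real on the real axis, we also have
\begin{equation}\label{ReF}
\RE F(z+iy)=g_z(iy).
\end{equation}

\para
It remains to find the boundary values. Let $u=z+iy$, so that $\Lambda^z_N(iy)\psi=\Phi(u,u)\psi$, and take the trace of this matrix equation. The prefactors in \eref{Phi} lie between fixed positive constants, and
\[
\sum_{l,r}\Tr\,A_{lr}\psi A_{lr}^\dagger=\Tr\,A(\psi\otimes1)A^\dagger ,
\qquad \Tr\psi\le\Tr(\psi\otimes1)\le E\,\Tr\psi .
\]
Here $\psi\otimes1$ is $\psi$ acting on the first $n$ steps of $H_{n+1}$. By \eref{uni} the singular values of $X(u)$ lie between $|\rho(u)|/\|X(-u)\|$ and $\|X(u)\|$. Those of $A(u)$ lie between the $n$-th powers of these numbers. Letting $n\to\infty$ and using \eref{ReF},
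\[
\log\frac{|\rho(u)|}{\|X(-u)\|}\ \le\ \RE F(u)\ \le\ \log\|X(u)\| .
\]
Both bounds tend to $\frac12\log\rho(iy)$ as $u\to iy$. So $\RE F$ has the same boundary values as $\varphi$ on the left edge, and by symmetry on the right. The bounds also show that $|\RE F|$ grows at most polynomially on a sequence of segments as in (\ref{PL}). Therefore $\RE F=\varphi$, and we arrive at
\begin{theo}\label{main2}
Suppose that {\rm (P1)--(P3)} hold. Then for $0<u<\chi$ the largest eigenvalue of the transfer matrix satisfies
\[
\lim_{N\to\infty}N^{-1}\log\Lambda_N(u)=\varphi(u),
\]
the limit being over even $N$, with $\varphi$ given by \eref{phi}. This function extends holomorphically to the open physical strip.
\end{theo}

\section{Some solvable models}

\subsection{One and two colours}

For one colour, take the Temperley-Lieb generator acting on paths in an $A$-$D$-$E$ Dynkin diagram \cite{Pas}, with loop weight $2\cos\chi$. Then $\rho(u)=\sin(\chi-u)\sin(\chi+u)$, and Theorem~\ref{main1} applies. It also applies to the Andrews-Baxter-Forrester models in regime III \cite{ABF}, where the sines become theta functions $\vartheta_1$ whose zeros have real parts in $\pi\Z$.

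For two colours, take heights $(a,a')$ with $1\le a,a'\le h-1$ and $h\ge4$. Red edges change $a$ by $\pm1$, and blue edges change $a'$ by $\pm1$. Put $\gamma=\pi/h$, and let $\mu(e)$ be the ratio of the values of $\sin(a\gamma)\sin(a'\gamma)$ at the end and the start of $e$. The bubble algebra with both loop weights equal to $2\cos\gamma$ acts on paths. Cups and caps act by the red or blue parts of the $\omega$'s, and a crossing exchanges the order of a red and a blue step.

Let $I$ and $I'$ be the sums of the diagrams with two parallel lines of equal and of unequal colours respectively. Let $U$ and $U'$ be the corresponding sums of cup-cap diagrams, and $C$ the sum of the two crossings. With $\lambda=(\pi-\gamma)/2$ and $\chi=3\lambda-\pi$, define
\begin{eqnarray*}
X(u)&=&\sin(\chi-u)\,[\,\sin(\lambda-u)\,I+\sin\lambda\;I'\,]
+\sin u\,[\,\sin(\gamma+u)\,U+\sin\lambda\;U'\,]\\
&&+\sin u\,\sin(\chi-u)\,C .
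\end{eqnarray*}
This is the solution of \eref{ybe} given in \cite{GP} and \cite[\S3.3]{GM}, multiplied by $\sin\lambda\sin\chi$, after the automorphism which negates blue cups and caps. (The loop weight is printed in \cite{GM} as $-2\cos\lambda$. Equation \eref{uni} requires $-2\cos2\lambda=2\cos\gamma$.)

All five elements are Hermitian. The mirror exchanges $I$ with $U$ and $I'$ with $U'$, and fixes $C$. As $\lambda=\chi+\gamma$, equations \eref{herm} and \eref{cross} hold. Also
\[
\rho(u)=\sin(\chi-u)\sin(\chi+u)\sin(\lambda-u)\sin(\lambda+u).
\]
Since $0<\chi<\lambda<\pi/2$, we have $s=\chi$.
\begin{pr}
The bounds of Theorem~\ref{main1} hold for these two-colour models. At the isotropic point the free energy is
\[
\varphi(\chi/2)=\frac1{2\chi}\int_{-\infty}^\infty
\frac{\log[(\sinh^2y+\sin^2\chi)(\sinh^2y+\sin^2\lambda)]}{\cosh(\pi y/\chi)}\,dy .
\]
\end{pr}

\subsection{The eight-vertex model}

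Let $\mathrm{H},\Theta$ be Jacobi's theta functions with quarter-periods $K,K'$, and put $h(u)=-i\mathrm{H}(iu)$ and $g(u)=\Theta(iu)$. In the principal regime $0<u<\lambda<K'$ the weights are \cite[ch.~10]{Baxter}
\begin{eqnarray*}
a=g(\lambda)h(\lambda-u)g(u),\qquad & b=g(\lambda)g(\lambda-u)h(u),\\
c=h(\lambda)g(\lambda-u)g(u),\qquad & d=h(\lambda)h(\lambda-u)h(u).
\end{eqnarray*}
We use the spin formulation. There are two heights, every ordered pair of them is an edge, and $\mu=1$. The operator $X(u)$ keeps or flips the middle height of a path. It does so with weights $c,b$ if the outer heights agree, and with weights $a,d$ if they differ. All weights are strictly positive, so the free energy is insensitive to boundary conditions and equals that of the arrow model.

Equations \eref{ybe}--\eref{cross} hold with $\chi=\lambda$ and
\[
\rho(u)=g(0)^2\,g(\lambda-u)h(\lambda-u)\,g(\lambda+u)h(\lambda+u).
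\]
The zeros of $\rho$ have real parts in $\pm\lambda+K'\Z$, so $s=\min(\lambda,K'-\lambda)$. Conditions (P1) and (P2) are clear. The only zeros in the open strip have $\RE u=K'-\lambda$, so (P3) holds unless $\lambda=2K'/3$. That value follows by continuity in the weights, which are strictly positive.

Put $x=\ee^{-\pi\lambda/2K}$, $q=\ee^{-\pi K'/K}$ and $\zeta=\ee^{-\pi(2u-\lambda)/2K}$. The product formulae for $\mathrm{H}$ and $\Theta$ give, for imaginary $u$,
\[
\log\frac{\rho(u)}{c(u)c(-u)}
=\sum_{m\ge1}\frac{(x^{2m}-q^m)^2}{m\,x^{2m}(1-q^{2m})}\left(2-2\cosh\frac{m\pi u}{K}\right).
\]
The weight $c$ has no zeros in the strip, so $\varphi$ may be read off term by term. Theorem~\ref{main2} thus proves Baxter's formula \cite{B72}:
\begin{pr}
Throughout the principal regime of the eight-vertex model,
\[
\lim_N\frac{\log\Lambda_N}{N}=\log c+\sum_{m\ge1}
\frac{x^{-m}(x^{2m}-q^m)^2(x^m+x^{-m}-\zeta^m-\zeta^{-m})}{m(1-q^{2m})(1+x^{2m})}.
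\]
\end{pr}
The other regimes reduce to this one, and its limits, by the symmetries of the model \cite[\S10.11]{Baxter}.

\subsection{The dilute $A_3$ model}\label{Sdil}

\para
This model has heights $1,2,3$, with an edge between consecutive heights and a loop at each. The regime related to the Ising model in a field has $\lambda=5\pi/16$, $\chi=3\lambda$ and nome $p=\ee^{-\epsilon}\in(0,1)$, the nome playing the part of the field. We use the following properties of its weights \cite{WNS,WPSN}.

Equations \eref{ybe}--\eref{cross} hold with $X(0)=1$. Here $\mu(a\to b)=S(b)/S(a)$, where $S(a)=(-1)^a\vartheta_1(4a\lambda)/\vartheta_4(2a\lambda)>0$, and
\[
\rho(u)=\frac{\vartheta_1(2\lambda-u)\vartheta_1(2\lambda+u)\vartheta_1(3\lambda-u)\vartheta_1(3\lambda+u)}
{\vartheta_1(2\lambda)^2\vartheta_1(3\lambda)^2}.
\]
The transfer matrix obeys
\begin{equation}\label{period}
T_N(u+\pi)=T_N(u),\qquad T_N(u+i\epsilon)=(p^{-2}\ee^{-4iu+6i\lambda})^N\,T_N(u).
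\end{equation}
The face with all four heights equal to $1$ has weight
\[
W(u)=\frac{\vartheta_1(6\lambda-u)\vartheta_1(3\lambda+u)-[S(2)/S(1)]\,\vartheta_1(u)\vartheta_1(3\lambda-u)}
{\vartheta_1(6\lambda)\vartheta_1(3\lambda)} .
\]

Thus $s=\pi-\chi=\pi/16$, which is much smaller than $\chi$. Moreover some weights change sign in $(0,\chi)$. However, modulo $\pi$ the two edges of the physical strip are only a distance $s$ apart. We use this to keep all zeros away from the edges, and then count zeros as $p$ varies.

\para
For any eigenvalue $\Lambda$ of $T_N$ put
\[
Z(u)=\Lambda(u)\Lambda(u+\chi)\,\rho(u)^{-N}-1 .
\]
This is holomorphic in $|\RE u|<s$. By \eref{period} it has period $i\epsilon$, and $\Lambda(u+\chi)=\Lambda(u-s)$. In this paragraph $D$ and $B$ refer to full rows, with $n=N$.

First, $Z$ vanishes to order $N$ at $u=0$. Split $H_2$ into the span of the $\omega_a$ and its orthogonal complement. By \eref{slide}, each column of $D(u+\chi,u)$ is block triangular for this splitting of its left and right indices. So $T_N(u+\chi)T_N(u)=\sum_LD_{LL}$ is a sum of two terms. The term from the span is $\rho(u)^N$, by \eref{slide2}. On the complement each column vanishes at $u=0$, by \eref{cup}, so the other term is $O(u^N)$.

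Next, $|Z|\le E^2+1$ on the lines $\RE u=\pm s/2$. Take $v=-\bar u$ with $0\le\RE u<s/2$. By \eref{uni} and \eref{herm} we have $D(u,v)^\dagger D(v,u)=|\rho(u)|^{2N}$. By \eref{train} the operator $B$ of \eref{Bdef} is then $|\rho(u)|^N$ times a unitary. Since $T_N(u)T_N(v)=\sum_LB_{LL}$, we get
\[
\|T_N(u)T_N(-\bar u)\|\le E^2|\rho(u)|^N .
\]
This extends by continuity to $\RE u=s/2$, where $-\bar u=u-s$. The other line follows from $Z(-\bar u)=\overline{Z(u)}$, a consequence of \eref{normal}.

The function $\tan(\pi u/2s)$ maps $|\RE u|<s/2$ onto the unit disc. So the Schwarz lemma gives, in this strip and for every integer $m$,
\[
|Z(u)|\le(E^2+1)\,|\tan(\pi(u-im\epsilon)/2s)|^N .
\]
Fix $\epsilon_0>0$. Choosing $m$ with $|\IM u-m\epsilon|\le\epsilon/2$, we see that for all large $N$ we have $|Z|\le\frac12$ on $|\RE u|\le s/4$. This holds for every eigenvalue and every $\epsilon\le\epsilon_0$. Fix such an $N$. Then no eigenvalue has a zero within $s/4$ of either edge of the physical strip. Since $\Lambda(\chi+iy)=\overline{\Lambda(iy)}$, we also have
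\begin{equation}\label{edge}
1/2\le|\Lambda|^2\,\ee^{-2N\varphi}\le3/2\qquad\mbox{on both edges.}
\end{equation}

\para
Attach to each eigenvalue its number of zeros in the physical strip, counted modulo $i\epsilon$. The resulting list of integers is independent of $\epsilon\in(0,\epsilon_0]$. Indeed, along any convergent sequence of values of $\epsilon$ we may pass to a subsequence on which the orthonormal eigenbases converge. The eigenvalues then converge locally uniformly in $u$. As no zero approaches the edges, Hurwitz's theorem applies. It is therefore enough to find an eigenvalue without zeros when $\epsilon$ is small.

Suppose that $\Lambda$ has a zero in the strip, and that $\epsilon\le 1$. Then it has at least $1/\epsilon$ zeros in the rectangle $s/4\le\RE u\le\chi-s/4$, $|\IM u|\le1$. Divide out their Blaschke factors for the strip, and use \eref{edge} and the maximum principle. This gives, for an absolute constant $c>0$,
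\begin{equation}\label{cost}
|\Lambda(\chi/2)|\le2\,\ee^{N\varphi(\chi/2)-c/\epsilon}.
\end{equation}

Let $d(x)$ be the distance from $x$ to $\pi/2+\pi\Z$. For real $x\notin\pi\Z$, the conjugate modulus transformation gives, uniformly in real $y$,
\[
\epsilon\log|\vartheta_j(x+iy)|=y^2-d(x)^2+o(1)\qquad(j=1,4;\ \epsilon\to0).
\]
Hence $\frac{\epsilon}{2}\log\rho(iy)=2y^2+o(1)$. Taking harmonic extensions, $\epsilon\varphi(x+iy)=2y^2+2x(\chi-x)+o(1)$. In units of $(\pi/16)^2$ this gives $\epsilon\varphi(\chi/2)\to15^2/2=112.5$.

In the same units $\epsilon\log[S(2)/S(1)]\to28$, and the denominator of $W$ contributes $36+49=85$. The two terms of $W(\chi/2)$ therefore have exponents
\[
85-4.5=80.5\qquad\mbox{and}\qquad85+28-0.5=112.5 .
\]
So $\log|W(\chi/2)|=\varphi(\chi/2)+o(1/\epsilon)$. But $W(\chi/2)^N$ is a diagonal entry of the Hermitian matrix $T_N(\chi/2)$. For small $\epsilon$ the eigenvalue of largest modulus thus violates \eref{cost}, and so has no zeros in the strip.

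It follows that there is an eigenvalue without zeros at $\epsilon=\epsilon_0$ also. Applying (\ref{PL}) and \eref{edge} to it, and recalling Proposition~\ref{upper}, we conclude:
\begin{theo}\label{dilute}
Consider the dilute $A_3$ model with $\lambda=5\pi/16$ and any nome $0<p<1$. For all large even $N$, and throughout $0\le\RE u\le3\lambda$,
\[
2^{-1/2}\,\ee^{N\varphi(u)}\le\|T_N(u)\|\le E\,\ee^{N\varphi(u)}.
\]
\end{theo}
The function $\varphi$ is the free energy proposed in \cite{WNS}. It is shown there to have leading singularity $p^{16/15}$, which corresponds to the Ising magnetic exponent $\delta=15$. (By contrast, the free energy of the square lattice Ising model in a non-zero field satisfies no algebraic differential equation in the coupling \cite{LT}.)

\section{Conclusions and discussion}

We have shown that, for the models considered, the free energy is determined by the scalar $\rho(u)$ in the way that the inversion relation method predicts. The hypotheses of Theorems~\ref{main1} and~\ref{main2} are identities for a few faces, together with (P1)--(P3) in the second case. For a model built from a diagram algebra most of them can be checked in the algebra itself. What the representation must supply is a positive inner product compatible with the reflections of diagrams.

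That requirement is also the main limitation. For the two-colour model we have treated the loop weights $2\cos(\pi/h)$, and our argument says nothing about the values in between. The same is true of the dilute $O(n)$ model at generic $n$. We have no general result when $s<\chi$ and the weights have both signs; section~\ref{Sdil} used the periodicity and the ordered limit of one particular model. Models without the difference property, such as the chiral Potts model, lie outside our setting.

Finally, the other standard calculations for solvable models, those of central charges and of order parameters, rest on similar assumptions of analyticity, and we have not proved these. Identity \eref{squares} holds at finite size, and the construction behind it makes sense for fused rows. It would be interesting to see whether it also yields the patterns of zeros assumed in \cite{KP}.

\end{document}
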